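\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
{\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{exam}{Example}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bPhi}{\overline{\Phi}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{On virtual bi-orderings of Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Artin group has a subgroup of finite index with a total ordering that is invariant under multiplication on both sides. The proof describes a pure element by its holonomy functions. These are locally constant functions from compactified orbits of tuples of roots to unipotent groups, and the ordering reads their leading value. The construction replaces the Magnus type orderings of pure braid groups when the Coxeter group is infinite.
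\end{abstract}
\maketitle

\section{Introduction}

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$. Its {\it Artin group} is
\[
A=\Bigl\langle\, \sigma_{s}\ (s\in S)\ \Bigm|\ \underbrace{\sigma_{s}\sigma_{t}\sigma_{s}\cdots}_{m_{st}}=\underbrace{\sigma_{t}\sigma_{s}\sigma_{t}\cdots}_{m_{st}}\ \ (s\neq t,\ m_{st}<\infty)\Bigr\rangle .
\]
The relations $\sigma_{s}^{2}=1$ turn $A$ into the Coxeter group $W$, and the kernel $P$ of $A\to W$ is the {\it pure Artin group}. When $W$ is a symmetric group, $A$ is the braid group $B_{n}$. A {\it bi-ordering} of a group is a total ordering invariant under both left and right multiplication.

The theory of braid orderings has two halves. The first concerns left-invariant orderings of $B_{n}$, such as the Dehornoy ordering \cite{deh} and the Thurston type orderings \cite{sw}, whose restrictions to positive braids were described by Burckel \cite{bu} and Ito \cite{ito}. For $n\geq 3$ none of them is a bi-ordering. In fact no Artin group with a label $3\leq m_{st}<\infty$ is bi-orderable, because $\sigma_{s}\sigma_{t}$ and $\sigma_{t}\sigma_{s}$ are distinct elements with the same $m_{st}$-th power. The second half concerns the pure braid group, which is bi-orderable \cite{fr},\cite{kr}. Thus the braid groups are {\it virtually} bi-orderable.

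How much of this theory survives for Artin groups is one of the problems raised in \cite[Chapter XVI]{ddrw}. See \cite{fg} for recent work on the first half. As for the second half, right-angled Artin groups are bi-orderable \cite{dt}. When $W$ is finite, Marin proved that $P$ is residually torsion-free nilpotent, hence bi-orderable \cite{ma}. To our knowledge, the published cases of virtual bi-orderability all belong to special families such as these.

In this paper we prove the general case.

\begin{thm}
\label{thm:main}
Every Artin group is virtually bi-orderable. More precisely, $W$ has a normal subgroup of finite index whose preimage in $A$ is bi-orderable.
\end{thm}

When $W$ is infinite, it is not enough to order $P$, or even to prove that $P$ is residually torsion-free nilpotent. We need an ordering of $P$ that is invariant under conjugation by a subgroup of finite index in $A$. Extensions of bi-orderable groups need not admit such an ordering (Example \ref{exam:rotation}).

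We obtain it from a description of the conjugation action on $P$. Let $\Phi=\Phi^{+}\sqcup\Phi^{-}$ be the root system of a finitely generated Coxeter group. Let $\bPhi=\Phi\cup\{+\infty,-\infty\}$ be the disjoint union of the one-point compactifications of the discrete sets $\Phi^{+}$ and $\Phi^{-}$. Each element of the Coxeter group changes the sign of finitely many roots, so the group acts on $\bPhi$ by homeomorphisms fixing $\pm\infty$.

\begin{thm}
\label{thm:holonomy}
Let $A$ be an Artin group. There are a finitely generated Coxeter group $W'$ with root system $\Phi$, a homomorphism $g\mapsto \bar{g}$ from $A$ to $W'$ whose kernel $P'$ contains $P$, and a sequence of triples $(K_{n},N_{n},F^{n})$ with the following properties.
\begin{enumerate}
\item $K_{n}$ is a closed $W'$-invariant subset of a finite power of $\bPhi$, and $N_{n}$ is a torsion-free nilpotent group.
\item $p\mapsto F^{n}_{p}$ is a homomorphism from $P'$ to the group of locally constant functions $K_{n}\to N_{n}$.
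\item For $g\in A$, $p\in P'$ and $x\in K_{n}$, the elements $F^{n}_{gpg^{-1}}(\bar{g}x)$ and $F^{n}_{p}(x)$ are conjugate in $N_{n}$.
\item If $p\neq 1$, then $F^{n}_{p}$ is not identically $1$ for some $n$.
\end{enumerate}
\end{thm}

We call the $F^{n}_{p}$ the {\it holonomy functions} of $p$. Their supports are usually infinite. However, they are closed, and we show that closed sets have a greatest point for an ordering that a finite index subgroup of $W'$ preserves. The sign of $p$ is read at that point.

Theorem \ref{thm:main} has the following consequences for all Artin groups.

\begin{cor}
\label{cor:consequences}
For every Artin group $A$ there is an integer $e\geq 1$ such that the following hold.
\begin{enumerate}
\item If $g^{k}=h^{k}$ for some $k\geq 1$, then $g^{e}=h^{e}$. If some nonzero powers of $g$ and $h$ commute, then $g^{e}$ and $h^{e}$ commute.
\item Every infinite finitely generated subgroup of $A$ has a subgroup of index at most $e$ which maps onto $\Z$.
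\item For every field $k$, the group algebra $k[A]$ embeds in the ring of $e\times e$ matrices over a division ring.
\end{enumerate}
\end{cor}

The proof uses three substantial results from the literature. The first is the theorem of Haglund and Wise that Coxeter groups are virtually special \cite{hw2}. The second is a detection theorem for the action of Artin groups by spherical twists, from the recent preprint \cite{oai}, which builds on \cite{hl} and \cite{bt}. The third is the theorem of Kashiwara, Kim, Oh and Park on braid symmetries of bosonic extensions \cite{kkop2}. The last two serve only to prove part (4) of Theorem \ref{thm:holonomy}.

The paper is organized as follows. Section 2 fixes the notation, orders the compactified root system, and states the detection theorem. In Section 3 we construct the holonomy functions and give examples. Theorems \ref{thm:holonomy} and \ref{thm:main} are proved in Section 4. Section 5 proves Corollary \ref{cor:consequences} and compares our orderings with the known braid orderings.

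We end with a word on the origin of the construction. Our crossing maps are a Kac--Moody version of the braid group action on Stokes data and on dual Poisson--Lie groups \cite{dkp},\cite{bo}. The idea of ordering a pure group through a faithful unipotent action is that of \cite{kr} and \cite{ma}. The new points are that each finite-dimensional piece of the action depends on the signs of only finitely many roots, and that this finiteness produces invariant orderings.

\section{Root systems and twists}

\subsection{Artin groups of graphs}

Let $\Lambda$ be a finite graph without loops, with vertex set $I$. Multiple edges are allowed. Let $A_{\Lambda}$ be the Artin group in which $m_{ik}$ is $2$, $3$ or $\infty$ according as $i$ and $k$ are joined by no edge, one edge, or several edges. We write $W_{\Lambda}$ and $P_{\Lambda}$ for its Coxeter group and its pure subgroup, and $g\mapsto\bar{g}$ for the map $A_{\Lambda}\to W_{\Lambda}$. The image of $\sigma_{i}$ is $s_{i}$.

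Let $\g$ be the symmetric Kac--Moody algebra of $\Lambda$ over $\Q$, with Chevalley generators $e_{i},f_{i}$ and simple roots $\alpha_{i}$ \cite{kac}. Its Weyl group is $W_{\Lambda}$. Let $\Delta=\Delta^{+}\sqcup(-\Delta^{+})$ be the set of all roots and $\Phi\subset\Delta$ the set of real roots, which is the root system of the Coxeter group $W_{\Lambda}$. The root spaces $\g_{\mu}$ are finite-dimensional, and $W_{\Lambda}$ preserves the signs of the imaginary roots. The only root in $w\Delta^{+}$ which is not in $ws_{i}\Delta^{+}$ is $w\alpha_{i}$.

Let $\omega$ be the Chevalley involution, so that $\omega(e_{i})=-f_{i}$ and $\omega(\g_{\mu})=\g_{-\mu}$. The automorphism
\[ r_{i}=\exp(\operatorname{ad}e_{i})\exp(-\operatorname{ad}f_{i})\exp(\operatorname{ad}e_{i}) \]
commutes with $\omega$, sends $e_{i}$ to $-f_{i}$, and sends $\g_{\mu}$ to $\g_{s_{i}\mu}$. The assignment $\sigma_{i}\mapsto r_{i}$ defines an action $g\mapsto r_{g}$ of $A_{\Lambda}$ on $\g$. The square $r_{i}^{2}$ acts on $\g_{\mu}$ by $(-1)^{(\mu,\alpha_{i})}$. Since $P_{\Lambda}$ is normally generated by the $\sigma_{i}^{2}$, each $r_{p}$ with $p\in P_{\Lambda}$ acts through a {\it sign character}, that is, a homomorphism from the root lattice to $\{\pm1\}$.

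\subsection{Orderings of roots}

\begin{lem}
\label{lem:rootorder}
The group $W_{\Lambda}$ has a normal subgroup $\Gamma$ of finite index which is bi-orderable and preserves a total ordering of $\Phi$.
\end{lem}

\begin{proof}
Niblo and Reeves constructed a proper action of $W_{\Lambda}$ on a CAT(0) cube complex $X$ whose half-spaces correspond equivariantly to the elements of $\Phi$ \cite{nr}. By \cite{hw2}, there is a torsion-free subgroup $\Gamma$ of finite index such that $\Gamma\backslash X$ is special. Passing to a smaller subgroup, we may assume that $\Gamma$ is normal and that $\Gamma\backslash X$ has a local isometry to the Salvetti complex of a right-angled Artin group $G$ \cite{hw1}. Then $\Gamma$ embeds in $G$, and $X$ embeds equivariantly as a convex subcomplex of the universal cover $Y$ of that Salvetti complex. Hence $\Phi$ embeds $\Gamma$-equivariantly in the set of half-spaces of $Y$.

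The group $G$ is bi-orderable \cite{dt}, so $\Gamma$ is too. The stabilizer of a half-space of $Y$ is conjugate to a subgroup $H$ generated by some of the standard generators. It therefore suffices to find a $G$-invariant ordering of each $G/H$. Let $L$ be the kernel of the standard retraction $G\to H$. We identify $G/H$ with $L$. Then $lh\in G$ acts on $L$ by $l'\mapsto lhl'h^{-1}$, and this preserves the restriction to $L$ of any bi-ordering of $G$.
\end{proof}

\begin{lem}
\label{lem:greatest}
Let $\Gamma$ be as in Lemma \ref{lem:rootorder}. For each $r$, the space $\bPhi^{\,r}$ has a $\Gamma$-invariant total ordering in which every nonempty closed subset has a greatest element.
\end{lem}

\begin{proof}
Extend the ordering of $\Phi$ to $\bPhi$ by making $-\infty$ least and $+\infty$ greatest. Compare two points of $\bPhi^{\,r}$ first by their numbers of infinite coordinates, and then lexicographically. This ordering is $\Gamma$-invariant.

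Let $C$ be closed and nonempty. Let $j$ be the largest number of infinite coordinates of a point of $C$, and let $C_{j}$ be the set of points of $C$ that attain it. Having at least $j$ infinite coordinates is a closed condition, so $C_{j}$ is compact. For $x\in C_{j}$, consider the points which have the same finite coordinates as $x$ and the same signs in the other coordinates. They form a neighborhood of $x$, and it meets $C_{j}$ only in $x$. Thus $C_{j}$ is discrete, hence finite. Its greatest element is the greatest element of $C$.
\end{proof}

\subsection{Detection by twists}

The {\it zigzag algebra} $Z$ of $\Lambda$ is a graded algebra over $\mathbb{C}$ \cite{hk}. It has a basis consisting of idempotents $1_{i}$ of degree $0$, the oriented edges in degree $1$, and elements $z_{i}$ of degree $2$. An oriented edge starting at $i$, followed by its reverse, gives $z_{i}$. All other products of basis elements of positive degree vanish.

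Put $P_{i}=Z1_{i}$. The group $A_{\Lambda}$ acts on the homotopy category of bounded complexes of finitely generated graded projective $Z$-modules. The generator $\sigma_{i}$ acts by the twist
\[ E\longmapsto \operatorname{Cone}(P_{i}\otimes 1_{i}E\to E). \]

\begin{thm}[\cite{oai}]
\label{thm:detection}
For every Artin group $A$ there are a finite graph $\Lambda$ without loops and pairwise disjoint sets of vertices $I_{s}$ $(s\in S)$ and $I_{f}$, none of which contains two adjacent vertices, such that:
\begin{enumerate}
\item The formula $\iota(\sigma_{s})=\prod_{i\in I_{s}}\sigma_{i}$ defines a homomorphism $\iota:A\to A_{\Lambda}$.
\item If $\iota(g)P_{i}$ is graded homotopy equivalent to $P_{i}$ for all $i\in I_{f}$, then $g=1$.
\end{enumerate}
\end{thm}

In \cite{oai}, the vertices of $\Lambda$ are called unfolded vertices, and $I_{s}$, $I_{f}$ are the vertices of colors $s$, $f$. The algebra defined there becomes $Z$ after a choice of dual bases in opposite arrow spaces. Part (1) follows from the finite unfolding lemma of that paper. Part (2) is its stabilizer formula $H(S,1)=A_{X}$ in the case $X=\emptyset$.

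We may assume that $\Lambda$ is bipartite. Indeed, consider the bipartite double cover, with vertex set $I\times\{\pm\}$. Send the shifted module $P_{i}\langle n\rangle$ to $P_{(i,(-1)^{n})}\langle n\rangle$. This identifies the category of $\Lambda$ with a direct summand of the category of the cover. The twist at $i$ becomes the product of the commuting twists at $(i,+)$ and $(i,-)$. Hence (1) and (2) hold for the cover, with the sets $I_{s}\times\{\pm\}$ and $I_{f}\times\{\pm\}$.

From now on we fix a bipartite $\Lambda$ and a homomorphism $\iota$ as in Theorem \ref{thm:detection}.

\section{Holonomy functions}

\subsection{Definition of the holonomy functions}

For $w\in W_{\Lambda}$, let $\n_{w}$ be the sum of the root spaces $\g_{\mu}$ with $\mu\in w\Delta^{+}$, and put $\n=\n_{1}$. Let
\[ U_{w}=U(\n_{w}[t])\subset U(\g[t]) \]
be the enveloping algebra of $\n_{w}[t]=\n_{w}\otimes\Q[t]$. Define an automorphism $\theta$ of $\g[t]$ by
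\[ \theta(a\otimes f(t))=\omega(a)\otimes f(t-1). \]

For $w,w'\in W_{\Lambda}$, the Lie algebra $\n_{w'}$ is the direct sum of the subalgebras $\n_{w'}\cap\n_{w}$ and $\n_{w'}\cap\omega\n_{w}$. By the Poincar\'e--Birkhoff--Witt theorem, the following formula defines a linear isomorphism.

\begin{defn}
The {\it crossing map} $c_{w,w'}:U_{w'}\to U_{w}$ is given by
\[ c_{w,w'}(yx)=\theta(x)\,y, \qquad y\in U\bigl((\n_{w'}\cap\n_{w})[t]\bigr),\quad x\in U\bigl((\n_{w'}\cap\omega\n_{w})[t]\bigr). \]
\end{defn}

\begin{lem}
\label{lem:gallery}
Let $\ell$ be the length function of $W_{\Lambda}$. If $\ell(w^{-1}w'')=\ell(w^{-1}w')+\ell(w'^{-1}w'')$, then $c_{w,w'}\,c_{w',w''}=c_{w,w''}$.
\end{lem}

\begin{proof}
By the length condition, a root lying in both $w\Delta^{+}$ and $w''\Delta^{+}$ also lies in $w'\Delta^{+}$. So $\n_{w''}$ is the direct sum of the three subalgebras
\[ \n_{w''}\cap\n_{w'}\cap\n_{w},\qquad \n_{w''}\cap\n_{w'}\cap\omega\n_{w},\qquad \n_{w''}\cap\omega\n_{w'}\cap\omega\n_{w}. \]
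Accordingly, $U_{w''}$ is spanned by products $yx_{1}x_{2}$. The map $c_{w',w''}$ sends such a product to $\theta(x_{2})yx_{1}$. Here $\theta(x_{2})y$ lies in $U((\n_{w'}\cap\n_{w})[t])$. Hence $c_{w,w'}$ sends the result to $\theta(x_{1})\theta(x_{2})y=\theta(x_{1}x_{2})y$, which is $c_{w,w''}(yx_{1}x_{2})$.
\end{proof}

For $g\in A_{\Lambda}$ we define the {\it holonomy} $h(w,g):U_{w\bar{g}}\to U_{w}$ by
\[ h(w,\sigma_{i})=c_{w,ws_{i}},\qquad h(w,\sigma_{i}^{-1})=c_{ws_{i},w}^{-1},\qquad h(w,gg')=h(w,g)\,h(w\bar{g},g'). \]
The two sides of a braid relation are reduced words for the same element of $W_{\Lambda}$. So $h(w,g)$ is well defined by Lemma \ref{lem:gallery}.

Next we identify all the spaces $U_{w}$ with the symmetric algebra $S(\n[t])$. Consider the linear isomorphism $\n\to\n_{w}$ which on $\g_{\mu}$ is the identity if $\mu\in w\Delta^{+}$, and is $\omega$ otherwise. Followed by symmetrization, it induces a linear isomorphism $\phi_{w}:S(\n[t])\to U_{w}$. Put
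\[ H(w,g)=\phi_{w}^{-1}\,h(w,g)\,\phi_{w\bar{g}}\in GL\bigl(S(\n[t])\bigr). \]
These operators satisfy
\begin{equation}
\label{eq:cocycle}
H(w,gg')=H(w,g)\,H(w\bar{g},g').
\end{equation}

We now cut $S(\n[t])$ into finite-dimensional pieces. Give $a\otimes t^{k}$ the {\it degree} $k+1$, and add degrees in products. Fix an integer $D$ and a finite sequence of roots $\mu_{1},\ldots,\mu_{d}$, with repetitions allowed. Call a product
\[ (a_{1}\otimes t^{k_{1}})\cdots(a_{m}\otimes t^{k_{m}}),\qquad a_{l}\in\g_{\lambda_{l}}, \]
{\it admissible} if its degree is at most $D$ and there are pairwise disjoint subsets $J_{1},\ldots,J_{m}$ of $\{1,\ldots,d\}$ such that each root $\lambda_{l}$ has the form $\sum_{j\in J_{l}}\pm\mu_{j}$.

Let $V=V(\mu_{1},\ldots,\mu_{d};D)$ be the span of the admissible products in $S(\n[t])$. This is a finite-dimensional graded space. There are countably many such spaces, and every monomial in root vectors lies in one of them. We attach two objects to $V$.
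\begin{itemize}
\item $\Theta$ is the finite set of roots of the form $\sum_{j\in J}\pm\mu_{j}$, where $J\subset\{1,\ldots,d\}$.
\item $N_{V}$ is the group of linear maps $u:V\to V$ such that $u-1$ strictly lowers the degree. It is torsion-free and nilpotent.
\end{itemize}

\begin{lem}
\label{lem:finite}
The operators $H(w,g)$ preserve $V$, and their restrictions lie in $N_{V}$. The restriction of $H(w,\sigma_{i}^{\epsilon})$ to $V$ depends only on the sign $\epsilon=\pm1$ and on the two sets $\Theta\cap w\Delta^{+}$ and $\Theta\cap ws_{i}\Delta^{+}$.
\end{lem}

\begin{proof}
Interchanging two adjacent factors of an admissible product in $U_{w}$ changes it by a product in which these factors are replaced by their bracket. This new product is again admissible, since we may unite the two subsets $J_{l}$, and its degree is smaller by one. It follows that $\phi_{w}(V)$ is the span of all admissible products in $U_{w}$, with the factors in any order. Both this span and the restriction of $\phi_{w}$ to $V$ depend only on $\Theta\cap w\Delta^{+}$.

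Let $w'=ws_{i}$ and $\alpha=w'\alpha_{i}$. By the above, $\phi_{w'}(V)$ is spanned by admissible products $yx$, where the factors of $x$ have root $\alpha$ and those of $y$ do not. The crossing map sends $yx$ to $\theta(x)y$. This is a sum of admissible products, because admissibility allows $\alpha$ to be replaced by $-\alpha$. Modulo lower degree, the crossing map just applies $\omega$ to the factors of $x$, and the identifications $\phi_{w}$, $\phi_{w'}$ undo this. So $H(w,\sigma_{i})$ restricts to an element of $N_{V}$.

If the two subsets of $\Theta$ in the statement are equal, then $\alpha\notin\Theta$. In this case $x=1$ and the restriction is the identity. If they differ, they determine $\alpha$, and therefore they determine the formula above.

This proves the lemma for $\sigma_{i}$. The claims for $\sigma_{i}^{-1}$ and for general $g$ follow from \eqref{eq:cocycle}.
\end{proof}

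List the real roots in $\Theta$ as $\nu=(\nu_{1},\ldots,\nu_{r})$. Let $K_{V}$ be the closure of the orbit $W_{\Lambda}\nu$ in $\bPhi^{\,r}$.

\begin{prop}
\label{prop:functions}
For each $p\in P_{\Lambda}$ there is a unique locally constant function $F_{p}:K_{V}\to N_{V}$ such that
\[ F_{p}(w^{-1}\nu)=H(w,p)|_{V}\qquad (w\in W_{\Lambda}). \]
For $p,p'\in P_{\Lambda}$ we have $F_{pp'}=F_{p}F_{p'}$. For $g\in A_{\Lambda}$ and $x\in K_{V}$, the elements $F_{gpg^{-1}}(\bar{g}x)$ and $F_{p}(x)$ are conjugate in $N_{V}$.
\end{prop}

\begin{proof}
Fix a word representing $p$, and let $v_{0}=1,v_{1},\ldots,v_{k}=1$ be the images of its prefixes in $W_{\Lambda}$. For $x=(x_{1},\ldots,x_{r})\in\bPhi^{\,r}$, let $\operatorname{sg}(x)$ be the array of signs of the points $v_{j}^{-1}x_{l}$. The map $\operatorname{sg}$ is locally constant.

The root $\nu_{l}$ lies in $wv_{j}\Delta^{+}$ if and only if $v_{j}^{-1}w^{-1}\nu_{l}$ is positive. Whether an imaginary root lies in $wv_{j}\Delta^{+}$ does not depend on $w$. So $\operatorname{sg}(w^{-1}\nu)$ determines all the sets $\Theta\cap wv_{j}\Delta^{+}$. By \eqref{eq:cocycle} and Lemma \ref{lem:finite}, we can write
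\[ H(w,p)|_{V}=\Psi(\operatorname{sg}(w^{-1}\nu)) \]
for some function $\Psi$. Every value of $\operatorname{sg}$ on $K_{V}$ is already taken on the dense orbit $W_{\Lambda}\nu$. Thus $F_{p}=\Psi\circ\operatorname{sg}$ is defined on $K_{V}$, and it is the only continuous extension.

By \eqref{eq:cocycle}, we have $H(w,pp')=H(w,p)H(w,p')$ and
\[ H(w,gpg^{-1})=H(w,g)\,H(w\bar{g},p)\,H(w,g)^{-1}. \]
These give the remaining assertions on the orbit, with $x=(w\bar{g})^{-1}\nu$ in the second. They extend to $K_{V}$ because all the functions involved are locally constant.
\end{proof}

\subsection{Examples}

The first example shows that the simplest holonomy functions are linking numbers.

\begin{exam}
\label{exam:linking}
Let $\alpha$ be a positive real root and $V=V(\alpha;2)$. For a root vector $a\in\g_{\alpha}$, the space $V$ has the basis $1$, $a$, $a\otimes t$. We have $\Theta=\{\pm\alpha\}$. A letter $\sigma_{i}^{\epsilon}$ which crosses the wall of $\alpha$ acts by $a\otimes t\mapsto a\otimes t-\epsilon a$, and the other letters act trivially.

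So $F_{p}$ records, for each root $\beta$ in the orbit of $\alpha$, the sum of the exponents of the letters of $p$ that cross the wall of $\beta$. For a pure braid this is twice the linking number of two strands. The function $F_{p}$ has finite support.
\end{exam}

With two roots, the points at infinity are needed.

\begin{exam}
\label{exam:infinite}
Let $\alpha=\alpha_{i}$, and let $\beta$ be a real root whose orbit under the stabilizer of $\alpha$ is infinite. Such pairs exist in type $\widetilde{A}_{3}$, for instance. Take $V=V(\alpha,\beta;2)$ and $p=\sigma_{i}^{2}$.

The space $V$ contains the space of Example \ref{exam:linking}. Hence $F_{p}(w^{-1}\nu)\neq 1$ for every $w$ that fixes $\alpha$. The support of $F_{p}$ is therefore infinite, and its greatest point has an infinite coordinate.
\end{exam}

The last example shows why some control of the conjugation action is necessary.

\begin{exam}
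\label{exam:rotation}
Let $z=(3+4\sqrt{-1})/5$, and let $\Z$ act on $L=\Z[z,z^{-1}]\subset\mathbb{C}$ by multiplication by $z$. Both $L$ and $\Z$ are torsion-free abelian, but $L\rtimes\Z$ is not virtually bi-orderable.

Indeed, $z$ is not a root of unity. So a subgroup of finite index contains a nonzero $a\in L$ and an element acting by some $z^{k}$ with negative real part. Then
\[ m\,z^{k}a+m\,z^{-k}a+m'a=0 \]
for some positive integers $m,m'$. A nontrivial product of conjugates of $a$ is thus trivial, which cannot happen in a bi-ordered group.
\end{exam}

\section{Construction of the ordering}

It remains to show that the holonomy detects the elements of $A$. We pass from twists to crystals, and then from crystals to crossing maps. For finite type, the faithfulness of the intermediate action on the bosonic extension was proved by another method in \cite{kkop3}.

\subsection{From twists to crystals}

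Let $B(\infty)$ be the crystal of $U_{q}(\n)$, with its two crystal structures $(\varepsilon_{i},\tilde{e}_{i},\tilde{f}_{i})$ and $(\varepsilon_{i}^{*},\tilde{e}_{i}^{*},\tilde{f}_{i}^{*})$. We write $\tilde{e}_{i}^{\max}b=\tilde{e}_{i}^{\,\varepsilon_{i}(b)}b$, and likewise for the starred structure. Saito's reflection \cite{sa} is the bijection
\[ \Sigma_{i}:\{c\mid\varepsilon_{i}(c)=0\}\to\{c'\mid\varepsilon_{i}^{*}(c')=0\} \]
characterized by
\begin{equation}
\label{eq:saito}
\tilde{e}_{i}^{\max}(\Sigma_{i}c)=\tilde{e}_{i}^{*\max}c,\qquad \wt(\Sigma_{i}c)=s_{i}\wt(c).
\end{equation}

The {\it extended crystal} $\widehat{B}$ is the set of sequences $\bb=(b_{j})_{j\in\Z}$ in $B(\infty)$ whose terms almost all have weight zero. Following Park \cite{pa}, define a bijection $\mathsf{R}_{i}$ of $\widehat{B}$ by
\[ (\mathsf{R}_{i}\bb)_{j}=(\tilde{f}_{i}^{*})^{\varepsilon_{i}(b_{j-1})}\,\Sigma_{i}(\tilde{e}_{i}^{\max}b_{j}). \]

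Let $\Pi$ be the preprojective algebra of $\Lambda$, with simple modules $S_{i}$. For a module $M$, let $\hd_{i}M$ be its largest quotient, and $\soc_{i}M$ its largest submodule, that is a direct sum of copies of $S_{i}$.

Kashiwara and Saito identify $B(\infty)$ with the set of irreducible components of the varieties of nilpotent $\Pi$-modules \cite{ks}. We say that $M$ {\it represents} $b$ if its orbit is dense in the component $b$. We use two standard facts.
\begin{itemize}
\item[(a)] A nilpotent module with $\Ext^{1}(M,M)=0$ represents an element of $B(\infty)$. This follows from the formula for $\dim\Ext^{1}$ in \cite{cb}.
\item[(b)] Suppose that $M$ represents $b$. Then $\varepsilon_{i}(b)=\dim\hd_{i}M$, and the kernel of $M\to\hd_{i}M$ represents $\tilde{e}_{i}^{\max}b$. Dually, $\varepsilon_{i}^{*}(b)=\dim\soc_{i}M$, and $M/\soc_{i}M$ represents $\tilde{e}_{i}^{*\max}b$. This is how the crystal operators are constructed in \cite{ks}.
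\end{itemize}

Regard $Z$ as a differential graded algebra with zero differential, and let $\D$ be its category of twisted complexes. Write $S_{i}$ for the object given by $P_{i}$. The space $\Hom(S_{i},S_{k}[a])$ is the degree $a$ part of $1_{i}Z1_{k}$. So the $S_{i}$ are the simple objects in the heart of a bounded $t$-structure.

The objects of this heart are the twisted complexes whose differential consists of oriented edges. The condition that the differential has square zero says that the backtracks at each vertex add up to zero. Since $\Lambda$ is bipartite, this is the preprojective relation. So the heart is the category of finite-dimensional nilpotent $\Pi$-modules, and the two meanings of $S_{i}$ agree. For modules $M$ and $M'$, the space $\Hom(M,M'[a])$ vanishes unless $a\in\{0,1,2\}$. The trace form of $Z$ gives $\Hom(S_{i},M[2])\cong\Hom(M,S_{i})^{*}$.

Totalization sends a complex $E$ of graded projectives to an object of $\D$. A term $P_{i}\langle n\rangle$ in cochain degree $c$ becomes $S_{i}[-c-n]$. If $E$ is minimal, its indecomposable terms correspond to the composition factors of the cohomology modules of that object. The action of $\sigma_{i}$ becomes the spherical twist
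\[ \mathsf{T}_{i}X=\operatorname{Cone}\bigl(\Hom^{\bullet}(S_{i},X)\otimes S_{i}\to X\bigr), \]
which is an autoequivalence with $\mathsf{T}_{i}S_{i}=S_{i}[-1]$.

The next proposition combines a spectral sequence argument familiar from \cite{iu} with the relation between reflection functors and Saito's reflections \cite{bkt}.

\begin{prop}
\label{prop:crystal}
Let $X\in\D$ satisfy $\Hom(X,X[1])=0$. Then each cohomology module $H^{j}(X)$ represents an element $b_{j}$ of $B(\infty)$. The sequence $\bb(X)=(b_{j})$ satisfies $\bb(\mathsf{T}_{i}^{\pm1}X)=\mathsf{R}_{i}^{\pm1}\bb(X)$.
\end{prop}

\begin{proof}
There is a spectral sequence
\[ E_{2}^{p,q}=\bigoplus_{j}\Hom\bigl(H^{j}(X),H^{j+q}(X)[p]\bigr)\Longrightarrow\Hom(X,X[p+q]). \]
It is concentrated in the columns $p=0,1,2$, so $E_{2}^{1,0}$ survives and must vanish. By (a), each $H^{j}(X)$ represents some $b_{j}$. For the same reason, each $H^{j}(\mathsf{T}_{i}X)$ represents some $b'_{j}$.

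Let $K^{j}$ be the kernel of $H^{j}(X)\to\hd_{i}H^{j}(X)$, and put $a_{j}=\varepsilon_{i}(b_{j})$. Since $\Ext^{1}(S_{i},S_{i})=0$, we have $\hd_{i}K^{j}=0$, and hence $\Hom(S_{i},K^{j}[2])=0$. The triangle defining $\mathsf{T}_{i}K^{j}$ then shows that this object is a module, and that there is an exact sequence
\begin{equation}
\label{eq:reflection}
0\to K^{j}/\soc_{i}K^{j}\to\mathsf{T}_{i}K^{j}\to\Ext^{1}(S_{i},K^{j})\otimes S_{i}\to 0 .
\end{equation}
Its dimension vector is the image under $s_{i}$ of that of $K^{j}$. Moreover
\[ \Hom(S_{i},\mathsf{T}_{i}K^{j})=\Hom(S_{i}[1],K^{j})=0. \]

The object $X$ has a filtration whose successive factors, starting from the subobjects, are
\[ \ldots,\ K^{j-1}[1-j],\ S_{i}^{\,a_{j-1}}[1-j],\ K^{j}[-j],\ S_{i}^{\,a_{j}}[-j],\ \ldots \]
After we apply $\mathsf{T}_{i}$, each factor is again a shifted module, and the cohomological degrees are still non-decreasing. We obtain exact sequences
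\[ 0\to S_{i}^{\,a_{j-1}}\to H^{j}(\mathsf{T}_{i}X)\to\mathsf{T}_{i}K^{j}\to 0 . \]
As $\soc_{i}\mathsf{T}_{i}K^{j}=0$, the first term is $\soc_{i}H^{j}(\mathsf{T}_{i}X)$.

By (b), $\varepsilon_{i}^{*}(b'_{j})=a_{j-1}$. Also $K^{j}$ represents $c=\tilde{e}_{i}^{\max}b_{j}$, and $\mathsf{T}_{i}K^{j}$ represents $c'=\tilde{e}_{i}^{*\max}b'_{j}$. The first term of \eqref{eq:reflection} is a quotient of $K^{j}$, so it has no quotient $S_{i}$. It is therefore the kernel of $\mathsf{T}_{i}K^{j}\to\hd_{i}\mathsf{T}_{i}K^{j}$. By (b) again, it represents both $\tilde{e}_{i}^{*\max}c$ and $\tilde{e}_{i}^{\max}c'$. Now \eqref{eq:saito} gives $c'=\Sigma_{i}c$, and so $b'_{j}=(\mathsf{R}_{i}\bb(X))_{j}$.

The formula for $\mathsf{T}_{i}^{-1}$ follows by applying this to $\mathsf{T}_{i}^{-1}X$.
\end{proof}

\subsection{From crystals to crossing maps}

Let $N$ be the pro-unipotent group of $\n$. Its coordinate ring $\Q[N]$ is the graded dual of $U(\n)$. Let
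\[ R=\bigotimes_{j\in\Z}\Q[N] \]
be the ring of regular functions on sequences $(u_{j})_{j\in\Z}$ in $N$. It is graded by the root lattice, through the sum of the weights of the factors.

Let $\n^{i}$ be the sum of the positive root spaces other than $\g_{\alpha_{i}}$. It is stable under $r_{i}$. Let $N^{i}\subset N$ be the corresponding subgroup. Every element of $N$ is uniquely of the form $y\exp(ae_{i})$ with $y\in N^{i}$. Consider the invertible transformation
\begin{equation}
\label{eq:stokes}
\bigl(y_{j}\exp(a_{j}e_{i})\bigr)_{j\in\Z}\longmapsto\bigl(\exp(a_{j-1}e_{i})\,r_{i}(y_{j})\bigr)_{j\in\Z},
\end{equation}
and let $T_{i}$ be the automorphism of $R$ given by composition with its inverse.

\begin{thm}[\cite{kkop1},\cite{kkop2}]
\label{thm:kkop}
The ring $R$ has a basis $\{G(\bb)\mid\bb\in\widehat{B}\}$ such that $T_{i}\,G(\bb)=G(\mathsf{R}_{i}\bb)$. Each $G(\bb)$ is homogeneous for the grading by the root lattice modulo $2$.
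\end{thm}

This is the specialization at $q=1$ of the results cited, and we recall the dictionary. The bosonic extension of $\g$ is an ordered tensor product, over $j\in\Z$, of copies of the quantum coordinate ring of $N$. Its integral form specializes to $R$. It has a global basis indexed by $\widehat{B}$, homogeneous for the alternating sum of the weights \cite{kkop1}. The braid symmetries of \cite{kkop2} permute this basis according to $\mathsf{R}_{i}$.

The $i$-th symmetry sends the generator $f_{i,j}$, which specializes to the coordinate $a_{j}$, to $f_{i,j+1}$. On the part of each factor that specializes to the functions of $y_{j}$, it is Lusztig's symmetry. The latter is an isometry \cite[38.2.1]{lu} and specializes to $r_{i}^{\pm1}$ on $U(\n^{i})$. So the specialization is $T_{i}$.

The statement does not depend on the conventions. The anti-automorphism of $N$ fixing the $e_{k}$ interchanges left and right in \eqref{eq:stokes}. The automorphism $e_{k}\mapsto-e_{k}$ interchanges $r_{i}$ and $r_{i}^{-1}$. Relabelling the basis by $*$ interchanges the two crystal structures.

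\begin{prop}
\label{prop:faithful}
Let $g\in A$, and suppose that $p=\iota(g)$ lies in $P_{\Lambda}$. If $h(1,p)$ is the identity of $U_{1}$, then $g=1$.
\end{prop}

\begin{proof}
Fix a word for $p$ obtained from a word for $g$. We write $\tau_{p}$, $T_{p}$, $\mathsf{R}_{p}$, $\mathsf{T}_{p}$ for the corresponding products of the operators indexed by $I$ and their inverses.

Here $\tau_{i}$ is the automorphism $c_{1,s_{i}}\circ r_{i}$ of the vector space $U_{1}$. Since $\omega r_{i}(e_{i})=e_{i}$, it is given by
\begin{equation}
\label{eq:tau}
\tau_{i}(yx)=x(t-1)\,r_{i}(y),\qquad y\in U(\n^{i}[t]),\quad x\in U(\g_{\alpha_{i}}[t]).
\end{equation}
For $a\in A_{\Lambda}$, the automorphism $r_{a}$ commutes with $\theta$ and carries $U_{w}$ to $U_{\bar{a}w}$. Therefore
\[ r_{a}\,c_{w,w'}\,r_{a}^{-1}=c_{\bar{a}w,\bar{a}w'}. \]
In particular $\tau_{i}^{-1}=h(1,\sigma_{i}^{-1})\,r_{i}^{-1}$. By induction on the length of the word, $\tau_{p}=h(1,p)\,r_{p}$. Our hypothesis thus says that $\tau_{p}$ acts on $U_{1}$ through a sign character.

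For a finite set $J\subset\Z$, evaluation at the points of $J$ is a surjective homomorphism $\n[t]\to\n^{J}$. Dualizing, we obtain an embedding of $R$ in the dual space of $U_{1}$, compatible with the weights. The coalgebra $U_{1}$ consists of the distributions at the identity on the formal group of polynomial maps $t\mapsto u(t)\in N$. Formula \eqref{eq:tau} is the map on distributions induced by \eqref{eq:stokes}, with $u_{j}=u(j)$. So $T_{i}$ is the restriction to $R$ of the transpose of $\tau_{i}^{-1}$.

It follows that $T_{p}$ acts on $R$ through a sign character, and hence $T_{p}G(\bb)=\pm G(\bb)$ for all $\bb$. By Theorem \ref{thm:kkop}, $\mathsf{R}_{p}$ is the identity of $\widehat{B}$.

Let $i\in I_{f}$. We have $\Hom(S_{i},S_{i}[1])=0$, so Proposition \ref{prop:crystal} gives $\bb(\mathsf{T}_{p}S_{i})=\bb(S_{i})$. The cohomology of $\mathsf{T}_{p}S_{i}$ therefore has total dimension one. This means that the minimal complex of $pP_{i}$ has a single indecomposable term.

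The word for $p$ contains no letter $\sigma_{i}^{\pm1}$. A twist at a vertex $k$ only adds and cancels shifts of $P_{k}$. So the original term $P_{i}$ is still present, in its original bidegree, and $pP_{i}$ is graded homotopy equivalent to $P_{i}$. Theorem \ref{thm:detection} gives $g=1$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:holonomy} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:holonomy}]
Put $W'=W_{\Lambda}$, and map $A$ to $W'$ through $\iota$. The image of $\sigma_{s}$ is a product of commuting reflections, so the kernel $P'$ contains $P$.

Enumerate the spaces $V(\mu_{1},\ldots,\mu_{d};D)$, together with their defining data, as $V_{1},V_{2},\ldots$. Put $K_{n}=K_{V_{n}}$ and $N_{n}=N_{V_{n}}$. For $p\in P'$, let $F^{n}_{p}$ be the function that Proposition \ref{prop:functions} attaches to $\iota(p)$ and $V_{n}$. That proposition gives (1), (2) and (3).

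Suppose that all the $F^{n}_{p}$ are identically $1$. Then $H(1,\iota(p))$ is the identity on every $V_{n}$. These spaces span $S(\n[t])$, so $h(1,\iota(p))$ is the identity. By Proposition \ref{prop:faithful}, $p=1$. This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma\subset W'$ be the subgroup given by Lemma \ref{lem:rootorder}, and let $A_{0}$ be its preimage in $A$. This is a normal subgroup of finite index. It contains $P$, so it is the preimage of a subgroup of $W$.

Order each $K_{n}$ by Lemma \ref{lem:greatest}. Choose a bi-ordering of each $N_{n}$, which is possible because $N_{n}$ is torsion-free nilpotent. Among pairs $(n,x)$ with $x\in K_{n}$, we say that $(n,x)$ {\it precedes} $(n',x')$ if $n<n'$, or if $n=n'$ and $x>x'$.

Let $1\neq p\in P'$. By Theorem \ref{thm:holonomy}(4), there is a least $n$ for which $F^{n}_{p}$ is not identically $1$. The set $\{x\mid F^{n}_{p}(x)\neq1\}$ is closed because $F^{n}_{p}$ is locally constant. So it has a greatest point $x$. We call $(n,x)$ the {\it leading position} of $p$, and we declare $p$ {\it positive} if $F^{n}_{p}(x)>1$.

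The elements $p$ and $p^{-1}$ have the same leading position, and exactly one of them is positive.

Let $p$ and $p'$ be positive, and let $(n,x)$ be whichever of their leading positions comes first. At every position preceding $(n,x)$, the value of $pp'$ is $1$. At $(n,x)$ it is a product of two elements that are at least $1$, and one of them is greater than $1$. So $pp'$ is positive.

Let $g\in A_{0}$, and let $p$ have leading position $(n,x)$. By Theorem \ref{thm:holonomy}(3), the support of each $F^{m}_{gpg^{-1}}$ is the image under $\bar{g}$ of the support of $F^{m}_{p}$. Since $\bar{g}\in\Gamma$ preserves the ordering of $K_{n}$, the leading position of $gpg^{-1}$ is $(n,\bar{g}x)$. The value there is conjugate to $F^{n}_{p}(x)$, so it has the same sign. Thus the set of positive elements of $P'$ is invariant under conjugation by $A_{0}$.

Finally, fix a bi-ordering of $\Gamma$. Call $g\in A_{0}$ positive if $\bar{g}>1$, or if $\bar{g}=1$ and $g$ is a positive element of $P'$. The positive elements form a semigroup invariant under conjugation in $A_{0}$. It does not contain $1$, and it contains exactly one of $g$ and $g^{-1}$ for every $g\neq1$. Hence it is the positive cone of a bi-ordering of $A_{0}$.
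\end{proof}

\section{Consequences and relations with the braid orderings}

\subsection{Algebraic consequences}

The facts about bi-ordered groups used here are classical; see \cite{cr}.

\begin{proof}[Proof of Corollary \ref{cor:consequences}]
Let $e$ be the index of the normal bi-orderable subgroup $A_{0}$. Then $g^{e}\in A_{0}$ for every $g\in A$.

In a bi-ordered group roots are unique, and two elements commute whenever nonzero powers of them do. Applying this to $g^{e}$ and $h^{e}$ proves (1).

Let $H\subset A$ be infinite and finitely generated. Then $H\cap A_{0}$ is nontrivial and finitely generated, and it has index at most $e$ in $H$. Bi-orderable groups are locally indicable, so it maps onto $\Z$. This proves (2).

By the theorem of Malcev and Neumann, $k[A_{0}]$ embeds in a division ring. The algebra $k[A]$ is a free right $k[A_{0}]$-module of rank $e$, on which it acts faithfully by left multiplication. This proves (3).
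\end{proof}

\subsection{Comparison with Thurston type and Magnus type orderings}

When $W'$ is finite, we may take $\Gamma$ trivial, and every $K_{n}$ is finite. The holonomy functions then amount to a sequence of unipotent representations of the pure group. For braid groups the result resembles the Magnus type ordering of \cite{kr}, with linking numbers as the simplest invariants (Example \ref{exam:linking}). The compactification $\bPhi$ matters only when the Coxeter group is infinite.

These orderings cannot be obtained by restricting Thurston type orderings. For $n\geq5$, no left-invariant ordering of $B_{n}$ restricts to a bi-ordering of the pure braid group \cite{rr}.

They can nevertheless be made to share the well-ordering property. Compare two elements of $A_{0}$ first by exponent sum, and use the ordering of Theorem \ref{thm:main} to break ties. This is again a bi-ordering. If $S$ is nonempty, the elements of $A_{0}$ represented by positive words form a well-ordered set of type $\omega$, since there are finitely many of each length. By contrast, a finite Thurston type ordering gives the positive braids the type $\omega^{\omega^{n-2}}$ \cite{ito}.

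\begin{rem}
Our proof gives no explicit bound on the index $e$, which comes from the theorem of Haglund and Wise. It also does not show that $A$ is virtually residually torsion-free nilpotent, which would imply both Theorem \ref{thm:main} and residual finiteness. The holonomy functions depend on the signs of roots, and so they need not be invariant under any subgroup of finite index in $W'$. Only the ordering of their domains is invariant.
\end{rem}

\end{document}
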